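\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\parskip\smallskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}

\begin{document}

\title[Radical operator algebras and the free functional calculus]
{Radical operator algebras and the free analytic functional calculus}
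\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Contents}
{\it
\quad Introduction
\begin{enumerate}
\item[1.] Powers of noncommutative polynomials modulo homogeneous ideals
\item[2.] Periodic row coisometries and peak polynomials
\item[3.] Weighted models and their inductive limit
\item[4.] Quasinilpotence and the joint spectral radius
\item[5.] Weak density and joint invariant subspaces
\item[6.] Free functional calculus and radical Banach algebras
\end{enumerate}
\quad References
}

\section*{Introduction}

In a commutative Banach algebra, the joint spectrum of $a_1,\ldots,a_n$ tells us which functions can be applied to these elements. By the theorem of Shilov, Arens, and Calder\'on \cite{AC}, any function holomorphic near that set can. J.L.~Taylor proved the corresponding result for commuting operators \cite{T1}, and then began the search for a spectrum and a functional calculus for operators that do not commute \cite{T2}.

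For balls, such a calculus was constructed by G.~Popescu \cite{Po2}. His Fr\'echet algebra $Hol(B(\cX)^n_\gamma)$ of free holomorphic functions consists of the series $\sum a_\alpha Z_\alpha$ in $n$ noncommuting indeterminates such that $\sum_k \rho^k(\sum_{|\alpha|=k}|a_\alpha|^2)^{1/2}<\infty$ for all $\rho<\gamma$. Given $T=[T_1,\ldots,T_n]\in B(\cH)^n$, the assignment $Z_i\mapsto T_i$ extends to a continuous homomorphism of this algebra as soon as the joint spectral radius
$$
r(T):=\lim_{k\to\infty}\Bigl\|\sum_{|\alpha|=k}T_\alpha T_\alpha^*\Bigr\|^{1/2k}
$$
is less than $\gamma$. For the radii attached to other operator balls, see \cite{SSS}.

For commuting operators this growth condition is a spectral condition, because $r(T)$ is then the largest Euclidean norm of a point of the joint spectrum \cite{M}. A free Shilov--Arens--Calder\'on theorem would require something similar for arbitrary $n$-tuples. The first case to consider is that of a spectrum reduced to the origin. Let $\cR(T)$ be the norm closure of the polynomials in $T_1,\ldots,T_n$ without constant term, and assume that $\cR(T)$ is {\it radical}, i.e., all its elements are quasinilpotent. Then evaluation at $0$ is the only algebraically irreducible representation of $\CC I+\cR(T)$, and a square matrix of polynomials is invertible at $T$ exactly when it is invertible at $0$. Two questions arise.
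\begin{enumerate}
\item[(A)] Does it follow that $r(T)=0$?
\item[(B)] If $\dim\cH>1$, must $T_1,\ldots,T_n$ have a nontrivial joint invariant subspace?
\end{enumerate}

Both answers are affirmative for matrices and for compact operators (see \cite{RR}, \cite{ST1}). In general, both questions are old. Since $r(T)$ vanishes together with the Rota--Strang radius \cite{RS}, question (A) is the operator case of the problem whether every finite subset of a radical Banach algebra has joint spectral radius zero. This problem, and the related one of whether tensor products of radical Banach algebras are radical, are central to the work of Shulman and Turovskii (\cite{ST1}, \cite{TS}, \cite{ST2}). Question (B) is the finitely generated case of the problem whether a norm closed algebra of quasinilpotent Hilbert space operators is reducible (see \cite{RR}).

The closest examples known to us are the following. Guinand \cite{Gu} found a semigroup of nilpotent operators with two generators whose sum is not quasinilpotent. Hadwin, Nordgren, Radjabalipour, Radjavi, and Rosenthal \cite{HNRRR} found an algebra of nilpotent operators with semisimple norm closure. In both cases quasinilpotence is lost on passing to the closed algebra. Read \cite{Re1} constructed a quasinilpotent operator without invariant subspaces, but on $\ell^1$.

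We answer (A) and (B) in the negative, with a single pair of operators.

\begin{main}
There is a pair $T=[T_1,T_2]$ of operators on a separable infinite dimensional Hilbert space $\cH$ such that
\begin{enumerate}
\item[(i)] every operator in the norm closed algebra $\cR(T)$ is quasinilpotent;
\item[(ii)] $r(T)=1$;
\item[(iii)] $\cR(T)$ is $w^*$-dense in $B(\cH)$.
\end{enumerate}
\end{main}

We know of no earlier radical Banach algebra containing a finite set of positive joint spectral radius, and of no earlier closed radical algebra that is weakly dense in $B(\cH)$. A nonzero quasinilpotent operator without hyperinvariant subspaces would yield a transitive closed radical algebra, but that algebra lies in a commutant and is not dense. We make no claim about invariant subspaces of single operators.

In Section 1, we construct homogeneous ideals modulo which the order of vanishing of $f^N$ is much larger than $N$, for all polynomials $f$ with $f(0)=0$ at once. Counting the coefficients of a generic power is the idea behind Golod's nil algebras \cite{Go}, and imposing relations on aligned blocks is a method of Lenagan and Smoktunowicz \cite{LS}. The new point is that the estimate does not depend on the degree of $f$. This is what allows us to pass to the norm closure.

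In Section 2, we attach a finite dimensional row coisometry to each homogeneous polynomial of norm one, and we prove a peak interpolation lemma for it. Such coisometries are the compressions of finitely correlated representations, studied in \cite{DKS}.

In Section 3, we put weights on these coisometries and assemble them into the pair $T$, by the cutting and stacking procedure of ergodic theory. The weights are placed so that, as far as norms of polynomials are concerned, they act as a separate tensor factor.

In Section 4, we prove (i) and (ii). The weights force the homogeneous parts of an element of $\cR(T)$ to decay almost exponentially. A localization argument of Bochner--Phillips type \cite{BP} shows that the weights do not affect the spectrum.

In Section 5, we prove (iii). A predecessor of this part is Read's pair of isometries generating a weakly dense algebra \cite{Re2}.

In Section 6, we deduce that no condition on the matrix-valued spectrum can guarantee a free analytic functional calculus, and that the projective tensor product of two radical Banach algebras need not be radical. We also show that the answer to (A) remains negative when the elements of $\cR(T)$ are quasinilpotent at a uniform rate.

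\section{Powers of noncommutative polynomials modulo homogeneous ideals}

In this section, we fix the notation and prove the algebraic result on which the construction rests.

Let $\cP$ be the algebra of polynomials in two noncommuting indeterminates $Z_1,Z_2$. We write $\cP_k$ for the homogeneous polynomials of degree $k$, $[f]_k$ for the component of $f$ in $\cP_k$, and $\cP_+$ for the polynomials without constant term. The monomials $Z_\alpha$, where $\alpha$ runs over the free semigroup $\FF_2^+$, are declared orthonormal. The completion of $\cP$ is the full Fock space, on which the left creation operators act by $S_ip=Z_ip$. For homogeneous polynomials with $\deg a=\deg a'$, we have
\begin{equation}\label{prod}
\langle ab,a'b'\rangle=\langle a,a'\rangle\langle b,b'\rangle .
\end{equation}
In particular, $a(S)$ is an isometry if $a$ is a homogeneous unit vector. We shall use Popescu's von Neumann inequality \cite{Po1}: if $X_1X_1^*+X_2X_2^*\le I$, then $\|f(X)\|\le\|f(S)\|$ for all $f\in\cP$. A product of subspaces of $\cP$ means the linear span of the products of their elements. Intervals $[s,t)$ are intervals of integers.

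For a subspace $V\subset\cP_\ell$, $\ell\ge1$, define
$$
J(V):=\{p\in\cP:\ Z_\alpha pZ_\beta\perp V^m\ \text{ for all }\alpha,\beta\in\FF_2^+,\ m\ge1\}.
$$
This is a homogeneous two-sided ideal. If $V'\subset V^m$ for some $m\ge 1$, then $J(V)\subset J(V')$. We also set
$$
Q_{N,L}:=\text{\rm span}\,\{[f^N]_L:\ f\in\cP_+\}.
$$

\begin{lemma}\label{count}
Let $V\subset\cP_\ell$ be two dimensional, let $\lambda:=2^{1/\ell}$, and let $\pi:\cP\to\cP/J(V)$ be the quotient map. There is a constant $C$ such that
\begin{enumerate}
\item[(i)] $\dim\pi(\cP_k)\le C\lambda^k$ for all $k\ge0$;
\item[(ii)] $\dim\pi(Q_{N,L})\le C\lambda^{L-N/2}$ for all $N\ge1$ and $L\le4\ell N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cM_k$ be the sum of the spaces $\cP_aV^q\cP_b$ with $0\le a,b<\ell$, $q\ge0$, and $a+q\ell+b=k$, where $V^0:=\CC$. There are at most $\ell$ such triples, so $\dim\cM_k\le\ell4^\ell\lambda^k$. Any $k$ consecutive positions in a string of blocks of length $\ell$ consist of some whole blocks and at most two shorter pieces. Hence $V^m\subset\cP_{|\alpha|}\cM_k\cP_{|\beta|}$ whenever $|\alpha|+k+|\beta|=m\ell$. By \eqref{prod}, $\cP_k\ominus\cM_k\subset J(V)$. This proves (i).

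Put $d_k:=\dim\pi(\cP_k)$, and choose a basis of $\pi(\cP_+)$ made of homogeneous elements. Expand $\pi(f)$ in this basis, raise it to the power $N$, and collect the products that differ only in the order of their factors. It follows that $\pi(Q_{N,L})$ lies in the span of the symmetrized products of $N$ basis elements of total degree $L$. Its dimension is therefore at most the number $D(N,L)$ of multisets of $N$ basis elements of total degree $L$. We have
$$
\sum_{N,L}D(N,L)s^Nt^L=\prod_{k\ge1}(1-st^k)^{-d_k}.
$$
Take $s:=\lambda$ and $t:=\lambda^{-1-1/(8\ell)}$. Then $st^k\le st<1$, and $\sum_k d_kt^k<\infty$ by (i). So the product has a finite value $C'$. For $L\le4\ell N$, we obtain
$$
D(N,L)\le C'\lambda^{-N+L+L/(8\ell)}\le C'\lambda^{L-N/2}.
$$
This proves (ii).
\end{proof}

\begin{theorem}\label{kill}
Let $V\subset\cP_\ell$ be two dimensional, and let $w\in V^M$ be a unit vector, $M\ge1$. For every sufficiently large $N$, there is a unit vector $u\in V^{N^2}$ such that the two dimensional space
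$$
V':=Vuw\subset\cP_{\ell'},\qquad \ell':=(N^2+M+1)\ell,
$$
satisfies
$$
[f^{N^2}]_L\in J(V')\quad\text{ for all } f\in\cP_+ \text{ and } L\le\ell'.
$$
\end{theorem}

\begin{proof}
Let $\cE\subset\cP_{N^2\ell}$ be the sum of the spaces $\cP_aQ_{N,L}\cP_b$ with $L\le4\ell N$ and $a+L+b=N^2\ell$. By Lemma \ref{count},
$$
\dim\pi(\cE)\le(N^2\ell+1)^2C^3\lambda^{-N/2}\,2^{N^2}.
$$
For large $N$, this is less than $2^{N^2}=\dim V^{N^2}$. Since $V^{N^2}\perp J(V)$, orthogonality to $\cE$ imposes at most $\dim\pi(\cE)$ linear conditions on $V^{N^2}$. Hence there is a unit vector $u\in V^{N^2}$ with $u\perp\cE$. We also require that $N>2(M+1)\ell$, so that $\ell'\le2\ell N^2$.

Let $f\in\cP_+$ and $L\le\ell'$. The polynomial $[f^{N^2}]_L$ is a sum of products
$$
p=[f^N]_{L_1}\cdots[f^N]_{L_N},\qquad L_i\ge1,\quad L_1+\cdots+L_N=L.
$$
It suffices to show that $Z_\alpha pZ_\beta$ is orthogonal to every product
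$$
v=(v_1uw)(v_2uw)\cdots(v_muw),\qquad v_1,\ldots,v_m\in V,
$$
of the same degree.

Number the positions $1,\ldots,m\ell'$, and call a position exceptional if, in $v$, it is not occupied by one of the displayed copies of $u$. In $Z_\alpha pZ_\beta$, the factors of $p$ occupy $N$ adjacent intervals of lengths $L_1,\ldots,L_N$. Their union has length at most $\ell'$, so it contains at most $(M+1)\ell<N/2$ exceptional positions. Also, since $L\le 2\ell N^2$, fewer than $N/2$ of the numbers $L_i$ exceed $4\ell N$. Thus some interval has length $L_i\le4\ell N$ and contains no exceptional position. It lies within a single copy of $u$. Writing $v=v'uv''$ for that copy, we have
$$
Z_\alpha pZ_\beta\in\cP_{\deg v'}\,\cE\,\cP_{\deg v''}.
$$
By \eqref{prod}, this space is orthogonal to $v$.
\end{proof}

\section{Periodic row coisometries and peak polynomials}

In this section, we introduce the finite dimensional models from which $T$ will be assembled.

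We begin with two facts about nonzero homogeneous polynomials. Applying $a'(S)^*$ to both sides of the equality below, we see that
\begin{equation}\label{factor}
ab=a'b',\ \ \deg b\le\deg b'\quad\Longrightarrow\quad b'=db\ \text{ for some homogeneous } d.
\end{equation}
Next, if $ab=\mu ba$ with $\mu\in\CC$, then $a$ and $b$ are scalar multiples of powers of one homogeneous polynomial. Indeed, if $1\le\deg a\le\deg b$, then $b=da$ by \eqref{factor}. Hence $ad=\mu da$, and induction on the sum of the degrees applies.

Let $c\in\cP_\ell$ be a unit vector, $\ell\ge1$. We call $c$ {\it primitive} if it is not of the form $d^m$ with $d$ homogeneous and $m\ge2$. Define
$$
E_s(c):=\text{\rm span}\,\{S_\alpha^*c:\ |\alpha|=\ell-s\}\subset\cP_s,\qquad \cK_c:=\bigoplus_{s=0}^{\ell-1}E_s(c).
$$
Thus $E_0(c)=\CC1$. Define a pair $X^c=[X_1^c,X_2^c]$ on $\cK_c$ by
$$
(X_i^c)^*1:=S_i^*c,\qquad (X_i^c)^*\xi:=S_i^*\xi\quad\text{for }\xi\in E_s(c),\ s\ge1.
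$$
Each $X_i^c$ raises the index $s$ by one modulo $\ell$. Since $\sum_i\|S_i^*\xi\|^2=\|\xi\|^2$ for $\xi\in\cP_+$, we have $\sum_iX_i^c(X_i^c)^*=I$. For $\xi\in E_s(c)$ and $p\in\cP_k$, removing one letter at a time gives
\begin{equation}\label{back}
p(S)^*(\xi c^m)=\bigl(p(X^c)^*\xi\bigr)c^{m'}\quad\text{if } k\le m\ell,\quad\text{where } m':=\lfloor(s+m\ell-k)/\ell\rfloor .
\end{equation}
Taking adjoints in the definition, we also get
\begin{equation}\label{forward}
p(X^c)\xi=P_{E_{s+k}(c)}(p\xi)\quad\text{if } s+k<\ell .
\end{equation}

\begin{lemma}\label{model}
Let $c\in\cP_\ell$ be a unit vector and $X:=X^c$.
\begin{enumerate}
\item[(i)] If $p\in J(\CC c)$, then $p(X)=0$.
\item[(ii)] The vectors $X_\alpha1$ span $\cK_c$, and so do the vectors $X_\alpha^*1$.
\item[(iii)] If $c$ is primitive, then $c(X)^m$ converges, as $m\to\infty$, to the orthogonal projection onto $\CC1$.
\end{enumerate}
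\end{lemma}

\begin{proof}
In (i), we may assume that $p$ is homogeneous. For $\xi=S_\alpha^*c$ and any $\beta$, we have
$$
\langle p(S)^*(\xi c^m),Z_\beta\rangle=\langle c^{m+1},Z_\alpha pZ_\beta\rangle=0.
$$
So $p(X)^*\xi=0$, by \eqref{back}. Part (ii) follows from \eqref{forward} and from the equality $X_\alpha^*1=S_\alpha^*c$, valid for $1\le|\alpha|\le\ell$.

To prove (iii), let $A:=c(X)^*$. By \eqref{back}, $A$ preserves each $E_s(c)$ and acts on it by $A\xi=c(S)^*(\xi c)$. Thus $\|A\|\le1$ and $A1=1$. Suppose that $A\xi=\mu\xi$, where $|\mu|=1$ and $\xi\in E_s(c)$ is a unit vector with $0<s<\ell$. Then $\langle\xi c,c\xi\rangle=\mu$, and so $\xi c=\mu c\xi$. Consequently, $\xi$ and $c$ are multiples of powers of one polynomial, which contradicts primitivity. Hence $A$ has spectral radius less than one on $\cK_c\ominus\CC1$.
\end{proof}

We call $s\in[0,\ell)$ a {\it cut point} of $c$ if $c=b_sa_s$ for some unit vectors $a_s\in\cP_s$ and $b_s\in\cP_{\ell-s}$. In this case, $E_s(c)=\CC a_s$. In the next lemma, it is essential that the bound does not depend on the number of cut points.

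\begin{lemma}\label{peak}
Let $c\in\cP_\ell$ be a primitive unit vector, let $\Sigma$ be a set of cut points of $c$, and let $P_\Sigma$ be the orthogonal projection of $\cK_c$ onto $\bigoplus_{s\in\Sigma}E_s(c)$. For every $\epsilon>0$, there is $f\in\sum_{m\ge1}\cP_{m\ell}$ such that
$$
\|f(S)\|\le2\quad\text{ and }\quad\|f(X^c)-P_\Sigma\|\le\epsilon .
$$
\end{lemma}

\begin{proof}
Put $X:=X^c$ and $h_s:=a_sb_s$ for $s\in\Sigma$. Then $h_s^{m+1}=a_sc^mb_s$, while $a_s(X)1=a_s=b_s(X)^*1$. By Lemma \ref{model}(iii),
\begin{equation}\label{hs}
h_s(X)^m\to P_{\{s\}}\quad\text{ as } m\to\infty .
\end{equation}
In particular, no two of the unit vectors $h_s$ are proportional. The isometries $U_s:=h_s(S)$ satisfy $U_s^{*k}U_{t}^k=\langle h_t,h_s\rangle^kI$. We can therefore fix $k$ such that the row operator $[U_s^k:s\in\Sigma]$ has norm at most $\sqrt{3/2}$.

Let $\varphi_n(z):=(z+\cdots+z^n)/n$. If $U$ is an isometry, then $I-U^kU^{*k}$ is a sum of $k$ projections onto wandering subspaces for $U$. On each of them, $\varphi_n(U)$ has norm at most $n^{-1/2}$. Hence
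$$
\|\varphi_n(U)-U^k\varphi_n(U)U^{*k}\|=\|\varphi_n(U)(I-U^kU^{*k})\|\le kn^{-1/2}.
$$
It follows that $f_n:=\sum_{s\in\Sigma}\varphi_n(h_s)$ satisfies
$$
\|f_n(S)\|\le\Bigl\|\sum_{s\in\Sigma}U_s^k\varphi_n(U_s)U_s^{*k}\Bigr\|+|\Sigma|kn^{-1/2}\le\frac32+|\Sigma|kn^{-1/2}.
$$
By \eqref{hs}, $f_n(X)\to P_\Sigma$. Take $f:=f_n$ with $n$ large.
\end{proof}

\begin{lemma}\label{unroll}
Let $c\in\cP_\ell$ and $b\in \cP_+$ be homogeneous unit vectors, and let $c':=bc^M$. Then $E_{s+m\ell}(c')=E_s(c)c^m$ for $0\le s<\ell$ and $0\le m<M$. If $\xi\in E_s(c)$ and $m\le M-2$, then
$$
X_i^{c'}(\xi c^m)=\begin{cases}(X_i^c\xi)c^m&\text{ if } s<\ell-1,\\ (X_i^c\xi)c^{m+1}&\text{ if } s=\ell-1.\end{cases}
$$
\end{lemma}

\begin{proof}
If $|\beta|=\deg(bc^{M-m-1})$ and $|\alpha|=\ell-s$, then
$S_{\beta\alpha}^*c'=\langle bc^{M-m-1},Z_\beta\rangle(S_\alpha^*c)c^m$.
This gives the first assertion. Under the unitary maps $\xi\mapsto\xi c^m$, the action of $S_i^*$ between two consecutive spaces corresponds to that of $(X_i^c)^*$. Taking adjoints, we get the second assertion.
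\end{proof}

\section{Weighted models and their inductive limit}\label{construction}

In this section, we construct the pair $T$ and compute the norms of the polynomials in $T$.

We define inductively integers $\ell_j$, two dimensional spaces $V_j\subset\cP_{\ell_j}$, primitive unit vectors $c_j\in V_j$, and $\ell_j$-periodic sets $\Gamma_j\subset\ZZ$. We start with
$$
\ell_0:=1,\qquad V_0:=\cP_1,\qquad c_0:=Z_1,\qquad\Gamma_0:=\ZZ .
$$
Suppose that the data with index $j$ are given. Write $\cK_j:=\cK_{c_j}$, $X^{(j)}:=X^{c_j}$, and $\gamma_j:=|\Gamma_j\cap[0,\ell_j)|$. Let $T_i^{(j)}\in B(\cK_j)$ be equal to $2X_i^{(j)}$ on $E_s(c_j)$ if $s\in\Gamma_j$, and to $X_i^{(j)}$ on the other summands. Then
\begin{equation}\label{weight}
p(T^{(j)})\xi=2^{|\Gamma_j\cap[s,s+k)|}\,p(X^{(j)})\xi,\qquad p\in\cP_k,\ \xi\in E_s(c_j).
\end{equation}
In particular, $c_j(T^{(j)})=2^{\gamma_j}c_j(X^{(j)})$. By Lemma \ref{model}(ii),(iii) and \eqref{weight}, the algebra $\{f(T^{(j)}):f\in\cP_+\}$ contains the projection onto $\CC1$, and $1$ is cyclic for it and for its adjoint. So this algebra is $B(\cK_j)$. We pass to the index $j+1$ in three steps.

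\noindent{\it Step 1: the tolerance.} Choose a finite set $\cF_j\subset\cP_+$ with the following properties.
\begin{enumerate}
\item[(F1)] Every contraction on $\cK_j$ is within $2^{-j}$ of $g(T^{(j)})$ for some $g\in\cF_j$.
\item[(F2)] For every set $\Sigma$ of cut points of $c_j$, the set $\cF_j$ contains
$$
g_{j,\Sigma}:=\sum_{m\ge1}2^{-m\gamma_j}[f]_{m\ell_j},
$$
where $f$ is given by Lemma \ref{peak} for $c_j$, $\Sigma$, and $\epsilon=2^{-j}$.
\end{enumerate}
Note that $g_{j,\Sigma}(T^{(j)})=f(X^{(j)})$, by \eqref{weight}.

Choose $0<\delta_j\le\delta_{j-1}/2$, where $\delta_{-1}:=2$, so small that the following holds. Let $Y_1,Y_2$ be operators of norm at most $2$ on a Hilbert space containing $\cK_j$. If $Y_i|_{\cK_j}$ and $Y_i^*|_{\cK_j}$ are within $2\delta_j$ of $T_i^{(j)}$ and $T_i^{(j)*}$, respectively, then
\begin{equation}\label{close}
\|g(Y)|_{\cK_j}-g(T^{(j)})\|\le2^{-j},\qquad \|g(Y)^*|_{\cK_j}-g(T^{(j)})^*\|\le2^{-j},\qquad g\in\cF_j .
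\end{equation}
Such a $\delta_j$ exists, as one sees by replacing one letter at a time in each monomial. Fix an integer $K_j$ with $4K_j^{-1/2}\le\delta_j$, and put $M_j:=(K_j+2)\ell_j$.

\noindent{\it Step 2: the relations.} Apply Theorem \ref{kill} to $V_j$ and $w:=c_j^{M_j}$, with an even $N\ge4$ so large that
\begin{equation}\label{ratio}
\frac13\le\frac{K_j\ell_j+N^2/2}{N^2+M_j+1}\le\frac23 .
\end{equation}
Set $V_{j+1}:=V_juw$, $N_{j+1}:=N^2$, and $\ell_{j+1}:=(N^2+M_j+1)\ell_j$.

Suppose that $0\neq v\in V_j$ and $vuw=d^m$ with $m\ge2$. Then $\deg d\le\deg(uw)$, so $d$ is a right factor of $uw$, by \eqref{factor}. Again by \eqref{factor}, $m$ determines $d$, and hence $v$, up to a scalar. Only finitely many lines of $V_j$ arise in this way. So we can choose a primitive unit vector $c_{j+1}=vuc_j^{M_j}\in V_{j+1}$.

\noindent{\it Step 3: the weights.} By a {\it run} of $m$ periods starting at $\tau$, we mean the set $\tau+(\Gamma_j\cap[0,m\ell_j))$. Let $\Gamma_{j+1}$ be the $\ell_{j+1}$-periodic set whose part in $[0,\ell_{j+1})$ is the union of
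\begin{enumerate}
\item[(a)] the runs of $K_j$ periods starting at $\tau_q:=q((K_j+1)\ell_j+1)$, for $0\le q<\ell_j$;
\item[(b)] one run of $N^2/2$ periods starting at $M_j\ell_j$.
\end{enumerate}
We have $\tau_q\equiv q\pmod{\ell_j}$ and $\tau_q+K_j\ell_j\le(M_j-2)\ell_j$. The intervals carrying consecutive runs are separated by at least $\ell_j$ integers, also across the end of a period. The sets $\Gamma_{j+1}$ and $\Gamma_j$ agree on $[0,K_j\ell_j)$. This completes the induction.

Note that $K_j\to\infty$, $\ell_j\ge9^j$, and $\ell_j\ge N_j\ell_{j-1}$. If $k\ge j$, then $c_k$ lies in a power of $V_j$. So Theorem \ref{kill} and Lemma \ref{model}(i) give
\begin{equation}\label{vanish}
[f^{N_j}]_L(X^{(k)})=0,\qquad f\in\cP_+,\quad L\le\ell_j,\quad k\ge j\ge1 .
\end{equation}

\begin{lemma}\label{psi}
For $k\ge1$, the number $\psi(k):=\max_t|\Gamma_j\cap[t,t+k)|$ is the same for all $j$ with $\ell_j\ge k$. The function $\psi$ is nondecreasing, and
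$$
3^{-j}\ell_j\le\psi(\ell_j)=\gamma_j\le(2/3)^j\ell_j,\qquad\psi(k)\ge\sqrt k/3 .
$$
\end{lemma}

\begin{proof}
An interval of length $k\le\ell_j$ meets at most one run of $\Gamma_{j+1}$. Conversely, every pattern of length $k$ in $\Gamma_j$ occurs in the first run, since $K_j\ge2$. This proves the first assertion. Monotonicity is clear, and the bounds for $\gamma_j$ follow from \eqref{ratio}. Finally, $\psi(1)=1$, and if $\ell_{j-1}<k\le\ell_j$, then averaging over $t$ gives $\psi(k)\ge k\gamma_j/\ell_j\ge3^{-j}k\ge\sqrt k/3$.
\end{proof}

From now on, we regard $\cK_j$ as a subspace of $\cK_{j+1}$ by means of the isometry
\begin{equation}\label{embed}
\xi\mapsto K_j^{-1/2}\sum_{m=0}^{K_j-1}\xi c_j^m,
\end{equation}
which is well defined by Lemma \ref{unroll}. Let $\cH$ be the completion of $\bigcup_j\cK_j$. It is separable and infinite dimensional.

Since the weights agree on $[0,K_j\ell_j)$, Lemma \ref{unroll} shows that $T_i^{(j+1)}$ and $T_i^{(j)}$ coincide on $E_s(c_j)$ for $s<\ell_j-1$. Their adjoints coincide on $E_s(c_j)$ for $s>0$. On the one remaining summand, in either case, the two sums obtained from \eqref{embed} differ only in two end terms, each of norm at most $2K_j^{-1/2}\|\xi\|$. Thus
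$$
\|T_i^{(j+1)}|_{\cK_j}-T_i^{(j)}\|\le\delta_j,\qquad\|T_i^{(j+1)*}|_{\cK_j}-T_i^{(j)*}\|\le\delta_j .
$$
Since $\|T_i^{(j)}\|\le2$ and $\sum_{k\ge j}\delta_k\le2\delta_j$, the operators $T_i^{(j)}P_{\cK_j}$ converge strongly, together with their adjoints. We denote their limits by $T_1,T_2\in B(\cH)$. The pair $Y=T$ satisfies \eqref{close} for every $j$, and
\begin{equation}\label{exact}
T_i\xi=T_i^{(j)}\xi\quad\text{ for }\xi\in E_s(c_j),\ s<\ell_j-1 .
\end{equation}

Let $W_j$ be the bilateral weighted shift on $\ell^2(\ZZ)$ given, on the standard basis, by $W_j\varepsilon_t=2\varepsilon_{t+1}$ if $t\in\Gamma_j$, and $W_j\varepsilon_t=\varepsilon_{t+1}$ otherwise. Thus $\|W_j^k\|=2^{\psi(k)}$ for $1\le k\le\ell_j$. The runs in (a) were introduced to obtain the next result.

\begin{theorem}\label{norm}
For every $f\in\cP_+$,
$$
\|f(T)\|=\lim_{j\to\infty}\|f(X_1^{(j)}\otimes W_j,\,X_2^{(j)}\otimes W_j)\| .
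$$
\end{theorem}

\begin{proof}
Fix $j$ with $\ell:=\ell_j\ge\deg f$, and put $A:=f(X^{(j)}\otimes W_j)$. The space $\cK_j\otimes\ell^2(\ZZ)$ is the orthogonal sum of the reducing subspaces
$$
\cN_q:=\bigoplus_{t\in\ZZ}E_{(q+t)\bmod\ell}(c_j)\otimes\varepsilon_t,\qquad0\le q<\ell .
$$
Group the indices $t$ into the periods $[m\ell,(m+1)\ell)$. Then $A|_{\cN_q}$ becomes a block Laurent operator with diagonal entry $A_q'$, subdiagonal entry $A_q''$, and no other nonzero entries. Hence
$$
\|A|_{\cN_q}\|=\max_{|\zeta|=1}\|A_q'+\zeta A_q''\| .
$$
By \eqref{weight}, $A_0'+A_0''=f(T^{(j)})$. Therefore $\|f(T^{(j)})\|\le\|A\|$.

Let $B_q$ be the compression of $A|_{\cN_q}$ to the indices $0\le t<K_j\ell$. Testing on vectors of the form $(\bar\zeta^m\eta)_{0\le m<K_j}$, we get
$$
\|B_q\|\ge(1-1/K_j)^{1/2}\|A|_{\cN_q}\| .
$$
For these indices $t$, Lemma \ref{unroll} identifies $E_{(q+t)\bmod\ell}(c_j)\otimes\varepsilon_t$ with $E_{\tau_q+t}(c_{j+1})$. Moreover, $t\in\Gamma_j$ if and only if $\tau_q+t\in\Gamma_{j+1}$. By Lemma \ref{unroll} and \eqref{exact}, $B_q$ is thereby identified with the compression of $f(T)$ to $\bigoplus_{0\le t<K_j\ell}E_{\tau_q+t}(c_{j+1})$. Taking the maximum over $q$, we obtain
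$$
\|f(T^{(j)})\|\le\|f(X^{(j)}\otimes W_j)\|\le(1-1/K_j)^{-1/2}\|f(T)\| .
$$
Strong convergence gives $\|f(T)\|\le\liminf_j\|f(T^{(j)})\|$, and the result follows.
\end{proof}

\section{Quasinilpotence and the joint spectral radius}\label{radical}

In this section, we prove parts (i) and (ii) of the Main Theorem for the pair $T$ of Section \ref{construction}.

Let $\cQ$ be the $C^*$-algebra of bounded sequences $(A_j)$, $A_j\in B(\cK_j\otimes\ell^2(\ZZ))$, modulo the sequences tending to zero in norm. Its norm is $\limsup_j\|A_j\|$. Let $x_i$ and $y$ be the classes of $(X_i^{(j)}\otimes I)$ and $(I\otimes W_j)$, respectively. Then $y$ commutes with $x_1$ and $x_2$, and $x_1x_1^*+x_2x_2^*=1$. Since $\|y^k\|=2^{\psi(k)}$, Lemma \ref{psi} shows that $y$ has spectral radius one. By Theorem \ref{norm}, the map $f(T)\mapsto f(x_1y,x_2y)$ extends to an isometric homomorphism of $\cR(T)$ into $\cQ$. By \eqref{vanish},
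\begin{equation}\label{vanishx}
[f^{N_j}]_L(x)=0,\qquad f\in\cP_+,\quad L\le\ell_j,\quad j\ge1 .
\end{equation}

\begin{lemma}\label{fibre}
If $|\zeta|\le1$, then the map $f(T)\mapsto f(\zeta x_1,\zeta x_2)$, $f\in\cP_+$, extends to a bounded homomorphism $\Phi_\zeta:\cR(T)\to\cQ$ whose range consists of quasinilpotent elements.
\end{lemma}

\begin{proof}
The shift $W_j$ is unitarily equivalent to $e^{i\theta}W_j$. Integrating with respect to $\theta$, we get the Cauchy estimate
$\|[f]_k(X^{(j)})\|\,\|W_j^k\|\le\|f(X^{(j)}\otimes W_j)\|$.
By Theorem \ref{norm},
\begin{equation}\label{cauchy}
\|[f]_k(x)\|\le2^{-\psi(k)}\|f(T)\|,\qquad f\in\cP_+,\ k\ge1 .
\end{equation}
By Lemma \ref{psi}, $C:=\sum_{k\ge1}2^{-\psi(k)/2}$ is finite. Hence $\Phi_\zeta$ is well defined and bounded. Applying \eqref{cauchy} to $f^{N_j}$ and using \eqref{vanishx}, we obtain
$$
\|\Phi_\zeta(A)^{N_j}\|\le\sum_{L>\ell_j}2^{-\psi(L)}\|A\|^{N_j}\le C\,2^{-\gamma_j/2}\|A\|^{N_j}
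$$
for $A=f(T)$. The constants do not depend on $f$, so the inequality holds for all $A\in\cR(T)$. Since $\gamma_j/N_j\ge3^{-j}\ell_{j-1}\ge3^{j-2}$, the element $\Phi_\zeta(A)$ has spectral radius zero.
\end{proof}

\begin{theorem}\label{quasinil}
Every operator in $\cR(T)$ is quasinilpotent. Moreover, $f(T)$ is nilpotent for every $f\in\cP_+$.
\end{theorem}

\begin{proof}
Let $\cB$ be the closed unital subalgebra of $\cQ$ generated by $x_1,x_2,y$, and regard $\cR(T)$ as a subalgebra of $\cB$. Suppose that $A\in\cR(T)$ has positive spectral radius, and let $\mu$ be a point of maximal modulus in its spectrum. Since $\mu$ is a boundary point of the spectrum, $\mu-A$ is not left invertible in $\cB$. So it lies in a maximal left ideal $\cM$.

The Banach space $\cB/\cM$ is a simple $\cB$-module, and the central element $y$ acts on it as a module endomorphism. Let $\zeta$ belong to the spectrum of this endomorphism, so that $|\zeta|\le1$. A nonzero endomorphism of a simple module is bijective. Hence $y-\zeta$ acts as zero. Consequently, $f(x_1y,x_2y)$ and $f(\zeta x_1,\zeta x_2)$ act in the same way on $\cB/\cM$ for every $f\in\cP_+$. By continuity, the same is true of $A$ and $\Phi_\zeta(A)\in\cB$. But then $1+\cM$ is an eigenvector of $\Phi_\zeta(A)$ with eigenvalue $\mu\ne0$. This contradicts Lemma \ref{fibre}.

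If $\deg f\le\ell_{j-1}$, then $\deg f^{N_j}\le\ell_j$. In this case, \eqref{vanishx} gives $f(T)^{N_j}=0$.
\end{proof}

\begin{theorem}\label{radius}
For every $j$,
$$
\|c_j(T)\|=\Bigl\|\sum_{|\alpha|=\ell_j}T_\alpha T_\alpha^*\Bigr\|^{1/2}=2^{\gamma_j}.
$$
In particular, $r(T)=1$.
\end{theorem}

\begin{proof}
Let $k\ge j$. By \eqref{weight} and Lemma \ref{psi}, there is an operator $D$ with $\|D\|\le2^{\gamma_j}$ such that $T^{(k)}_\alpha=X^{(k)}_\alpha D$ for all $\alpha$ of length $\ell_j$. Hence $\sum_{|\alpha|=\ell_j}T_\alpha^{(k)}T_\alpha^{(k)*}\le4^{\gamma_j}I$, and this inequality passes to the limit $T$.

On the other hand, by \eqref{forward}, \eqref{weight}, and \eqref{exact}, $c_j(T)$ maps the vector $1\in E_0(c_{j+1})$ to $2^{\gamma_j}c_j\in E_{\ell_j}(c_{j+1})$. Since $c_j$ is a unit vector, we also have $\|c_j(T)\|\le\|[T_\alpha:|\alpha|=\ell_j]\|$. This proves both equalities. Finally, $\gamma_j/\ell_j\to0$ by Lemma \ref{psi}.
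\end{proof}

\section{Weak density and joint invariant subspaces}

In this section, we prove part (iii) of the Main Theorem. Property (F1) is not sufficient for this, because it gives no bound for the norms $\|g(T)\|$. We first obtain certain projections as limits of bounded sequences. A second limit then produces an operator of rank one.

\begin{lemma}\label{bounded}
The polynomials in {\rm(F2)} satisfy $\|g_{k,\Sigma}(T)\|\le2$.
\end{lemma}

\begin{proof}
Let $f$ be the polynomial used to define $g_{k,\Sigma}$. For $j\ge k$, the operator $C_j:=2^{-\gamma_k}W_j^{\ell_k}$ is a contraction, by Lemma \ref{psi}. We have
$$
g_{k,\Sigma}(X^{(j)}\otimes W_j)=\sum_{m\ge1}[f]_{m\ell_k}(X^{(j)})\otimes C_j^m .
$$
By the classical von Neumann inequality with matrix coefficients, the norm of this operator is at most $\max_{|\zeta|=1}\|f(\zeta X^{(j)})\|$. By Popescu's inequality, this is at most $\|f(S)\|\le2$. Now apply Theorem \ref{norm}.
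\end{proof}

\begin{theorem}\label{dense}
The algebra $\cR(T)$ is $w^*$-dense in $B(\cH)$. In particular, $T_1$ and $T_2$ have no nontrivial joint invariant subspace.
\end{theorem}

\begin{proof}
The $w^*$-closure $\cW$ of $\cR(T)$ is an algebra, and it contains the strong limits of its bounded sequences. Let
$$
\Sigma_j:=\{m_0\ell_0+\cdots+m_{j-1}\ell_{j-1}:\ 0\le m_i<K_i\}\subset[0,\ell_j),\qquad\Sigma_0:=\{0\}.
$$
The digits $m_i$ of $s\in\Sigma_j$ are unique. Put $a_s:=c_0^{m_0}\cdots c_{j-1}^{m_{j-1}}$. Since $c_i^{m_i+1}$ is a right factor of $c_{i+1}$, induction shows that $a_s$ is a right factor of $c_j$. So $s$ is a cut point of $c_j$, and $E_s(c_j)=\CC a_s$. Let $\xi_{j,s}\in\cH$ be the vector $a_s$, regarded as an element of $\cK_j$. By \eqref{embed},
\begin{equation}\label{refine}
\xi_{j,s}=K_j^{-1/2}\sum_{m=0}^{K_j-1}\xi_{j+1,s+m\ell_j}.
\end{equation}
The spaces $\cL_j:=\text{\rm span}\,\{\xi_{j,s}:s\in\Sigma_j\}$ increase with $j$, and so do the spaces $\cK_j\ominus\cL_j$. Let $\cL$ be the closure of $\bigcup_j\cL_j$, and let $\Omega:=\xi_{0,0}$.

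For $s,t\in\Sigma_j$, define an operator $e^j_{ts}$ on each $\cK_k$, $k\ge j$, as follows. If $\sigma\in\Sigma_k$ and $\sigma\equiv s\pmod{\ell_j}$, it sends $\xi_{k,\sigma}$ to $\xi_{k,\sigma-s+t}$. It vanishes on all the other summands $E_\sigma(c_k)$. These definitions are compatible with \eqref{embed}. They give a partial isometry $e_{ts}^j\in B(\cH)$ that vanishes on $\cL^\perp$.

First, we show that $e_{ss}^j\in\cW$. For $k\ge j$, put $\Sigma(k):=\{\sigma\in\Sigma_k:\sigma\equiv s\pmod{\ell_j}\}$. By (F2) and \eqref{close},
$$
\|(g_{k,\Sigma(k)}(T)-e^j_{ss})|_{\cK_k}\|\le2^{1-k}.
$$
By Lemma \ref{bounded}, the sequence $g_{k,\Sigma(k)}(T)$ is bounded. Hence it converges strongly to $e_{ss}^j$.

Next, let $s<t$ in $\Sigma_j$. By \eqref{factor}, $a_t=da_s$ for some $d\in\cP_{t-s}$. If $\sigma\in\Sigma(k)$, then $a_{\sigma-s+t}=da_\sigma$. Since $\Gamma_{i+1}$ and $\Gamma_i$ agree on $[0,K_i\ell_i)$ for every $i$, we also have
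$$
|\Gamma_k\cap[\sigma,\sigma-s+t)|=|\Gamma_j\cap[s,t)|=:\nu .
$$
Now \eqref{forward}, \eqref{weight}, and \eqref{exact} give $d(T)\xi_{k,\sigma}=2^\nu\xi_{k,\sigma-s+t}$. Therefore $e_{ts}^j=2^{-\nu}d(T)e_{ss}^j\in\cW$.

List the elements of $\Sigma_{j+1}$ in increasing order. Let $R_j$ be the sum of the operators $e_{ts}^{j+1}$ over all pairs in which $t$ is the successor of $s$. It is a contraction in $\cW$, which acts on $\cL_{j+1}$ as the truncated forward shift. Put
$$
n_j:=|\Sigma_j|,\qquad G_j:=\frac1{n_j}\sum_{m=1}^{n_j}R_j^m\in\cW .
$$
Let $\xi\in\cL_j$. By \eqref{refine}, the coordinates of $\xi$ in the ordered basis of $\cL_{j+1}$ consist of $K_j$ repetitions of one block of length $n_j$. The coordinates of $\Omega$ are all equal. Hence $G_j\xi$ and $\langle\xi,\Omega\rangle\Omega$ agree outside the first block. Since $G_j$ is a lower triangular contraction on $\cL_{j+1}$, the first block of either vector has norm at most $K_j^{-1/2}\|\xi\|$. Thus
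$$
\|G_j\xi-\langle\xi,\Omega\rangle\Omega\|\le2K_j^{-1/2}\|\xi\|,\qquad\xi\in\cL_j .
$$
Since $G_j$ vanishes on $\cL^\perp$, it converges strongly to the orthogonal projection $P_\Omega$ onto $\CC\Omega$. So $P_\Omega\in\cW$.

Finally, (F1) and \eqref{close} show that the sets $\{g(T)\Omega:g\in\cP_+\}$ and $\{h(T)^*\Omega:h\in\cP_+\}$ are dense in $\cH$. The operators $g(T)P_\Omega h(T)\in\cW$ therefore approximate every rank one operator in norm. Hence $\cW=B(\cH)$.
\end{proof}

Theorems \ref{quasinil}, \ref{radius}, and \ref{dense} together prove the Main Theorem.

\section{Free functional calculus and radical Banach algebras}

In this section, we draw the consequences announced in the Introduction. The first one shows that Popescu's hypothesis on the joint spectral radius cannot be replaced by a hypothesis on the spectra of matrices of polynomials.

\begin{corollary}
For every $\gamma>0$, there is a pair $Y\in B(\cH)^2$ such that
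\begin{enumerate}
\item[(i)] $\sigma(P(Y))=\sigma(P(0))$ for every square matrix $P$ with entries in $\cP$;
\item[(ii)] the assignment $Z_i\mapsto Y_i$ does not extend to a continuous homomorphism from $Hol(B(\cX)^2_\gamma)$ to $B(\cH)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $Y:=\gamma T$. By Theorem \ref{quasinil}, the Jacobson radical of $M_d(\CC I+\cR(T))$ is $M_d(\cR(T))$. So the spectrum of $P(Y)$ in this algebra is $\sigma(P(0))$. Being finite, it is also the spectrum of $P(Y)$ as an operator. The polynomials $p_j:=\gamma^{-\ell_j}c_j$ tend to zero in $Hol(B(\cX)_\gamma^2)$, since $\|p_j(\rho S)\|=(\rho/\gamma)^{\ell_j}$. However, $\|p_j(Y)\|=2^{\gamma_j}\to\infty$, by Theorem \ref{radius}.
\end{proof}

\begin{corollary}
The following statements hold.
\begin{enumerate}
\item[(i)] There is a radical Banach algebra containing two elements whose Rota--Strang joint spectral radius is positive.
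\item[(ii)] There are two radical Banach algebras whose projective tensor product is not radical.
\item[(iii)] There is a radical Banach algebra with elements $a_1,a_2,b_1,b_2$ such that the operator $z\mapsto a_1zb_1+a_2zb_2$ on it is not quasinilpotent.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\cR:=\cR(T)$. Since $\|\sum_{|\alpha|=k}T_\alpha T_\alpha^*\|\le2^k\max_{|\alpha|=k}\|T_\alpha\|^2$, we have
$$
\lim_{k\to\infty}\max_{|\alpha|=k}\|T_\alpha\|^{1/k}\ge2^{-1/2}.
$$
This proves (i). The map $\Theta(C):=T_1CT_1^*+T_2CT_2^*$ on $B(\cH)$ is not quasinilpotent, because $\|\Theta^k(I)\|^{1/k}\to1$. The conjugate algebra $\overline\cR$ is radical. The contractive homomorphism on $\cR\,\widehat\otimes\,\overline\cR$ that sends $A\otimes\overline B$ to the map $C\mapsto ACB^*$ has $\Theta$ in its range. This proves (ii). For (iii), take the closed algebra of all operators
$$
\begin{pmatrix}A&C\\0&B^*\end{pmatrix},\qquad A,B\in\cR,\ C\in B(\cH).
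$$
It is radical. With $a_i:=T_i\oplus0$ and $b_i:=0\oplus T_i^*$, the operator in (iii) acts as $\Theta$ on the upper right corner.
\end{proof}

A finitely generated algebra in which $a^n=0$ for all $a$, with $n$ fixed, is nilpotent. One might therefore expect a positive answer to (A) when quasinilpotence holds at a uniform rate. Dixon and M\"uller \cite{DM} showed that a uniform rate does not control the products of arbitrary elements of the unit ball. Our last result shows that it does not even control the products of two fixed generators.

\begin{theorem}
There is a pair $Y$ of operators on a separable Hilbert space such that $r(Y)=1$ and
$$
\lim_{n\to\infty}\ \sup\{\|A^n\|^{1/n}:\ A\in\cR(Y),\ \|A\|\le1\}=0 .
$$
\end{theorem}

\begin{proof}
Let $x_1,x_2$ be as in Section \ref{radical}, and represent the $C^*$-algebra that they generate faithfully and unitally on a separable Hilbert space. Define
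$$
\phi(k):=\sqrt k+\sum_{j\ge1}2^{-j}\min\{k,\ell_j/2\},\qquad\omega_k:=e^{\phi(k)} .
$$
The function $\phi$ is concave, $\phi(0)=0$, and $\phi(k)/k\to0$. Let $W$ be the unilateral weighted shift $W\varepsilon_m=(\omega_{m+1}/\omega_m)\varepsilon_{m+1}$, $m\ge0$, and let $Y_i:=x_i\otimes W$. Since $\|W^k\|=\omega_k$ and $\sum_i x_ix_i^*=1$, we have $r(Y)=1$.

For $f\in\cP_+$, put $f_k:=[f]_k(x)$ and consider the seminorm
$$
|f|:=\Bigl\|\sum_k\omega_k^2f_k^*f_k\Bigr\|^{1/2}.
$$
The operator matrix of $f(Y)$ has the entry $(\omega_{m+k}/\omega_m)f_k$ in position $(m+k,m)$, and $|f|$ is the norm of its column with index $0$. Thus $\omega_k\|f_k\|\le|f|\le\|f(Y)\|$. Group the entries with $k\le m$ by diagonals, and those with $k>m$ by columns. By concavity, the $k$th partial diagonal has norm at most $|f|\omega_{2k}/\omega_k^2$, and the $m$th partial column has norm at most $|f|\omega_{2m}/\omega_m^2$. Since $\omega_{2k}/\omega_k^2\le e^{-(2-\sqrt2)\sqrt k}$, there is a constant $C$ such that
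\begin{equation}\label{equiv}
|f|\le\|f(Y)\|\le C|f|,\qquad f\in\cP_+ .
\end{equation}

Let $|f|\le1$ and $n:=2N_j+1$. Denote by $f^{<k}$ the sum of the components of $f$ of degree less than $k$, and define $f^{\le k}$ and $f^{\ge k}$ similarly. Sorting the terms of $f^n$ according to the first factor of largest degree, we get
$$
f^n=\sum_{i=1}^n\sum_{k\ge1}(f^{<k})^{i-1}\,[f]_k\,(f^{\le k})^{n-i}.
$$
One of the exponents $i-1$ and $n-i$ is at least $N_j$. Let $\kappa=(\kappa_1,\ldots,\kappa_{n-1})$ list the degrees of the factors other than the $i$th, and put $|\kappa|:=\sum_l\kappa_l$. By \eqref{vanishx}, applied to $f^{<k}$ or to $f^{\le k}$, the terms with given $i$, $k$, and $|\kappa|\le\ell_j$ add up to zero at $x$. They can be discarded without changing $|f^n|$.

For fixed $i$ and $\kappa$, the remaining terms add up to $p\,f^{\ge k_0}q$ for some $k_0\ge\max_l\kappa_l$. Here $p$ and $q$ are homogeneous, $\deg p+\deg q=|\kappa|$, and $\|p(x)\|\|q(x)\|\le\prod_l\omega_{\kappa_l}^{-1}$. Hence
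$$
|p\,f^{\ge k_0}q|\le\sup_{k\ge\max_l\kappa_l}e^{-\Delta(k,\kappa)},\qquad
\Delta(k,\kappa):=\phi(k)+\sum_l\phi(\kappa_l)-\phi(k+|\kappa|).
$$
Each summand in the definition of $\phi$ is subadditive, so its contribution to $\Delta$ is nonnegative. The square root contributes at least $\frac12\sum_l\sqrt{\kappa_l}$, because
$$
\sqrt{k+|\kappa|}-\sqrt k\le\frac{|\kappa|}{2\sqrt k}\le\frac12\sum_l\sqrt{\kappa_l}.
$$
The summand with index $j$ contributes at least $2^{-j-1}\ell_j$, because
$$
\min\{k,\ell_j/2\}+\sum_l\min\{\kappa_l,\ell_j/2\}\ge\ell_j .
$$
Indeed, if some $\kappa_l\ge\ell_j/2$, then also $k\ge\ell_j/2$. Otherwise, the sum over $l$ equals $|\kappa|>\ell_j$. Since $\sum_{k\ge1}e^{-\sqrt k/2}\le8$, we conclude that
$$
|f^n|\le n\,8^{n-1}\exp(-2^{-j-1}\ell_j).
$$

Let $\beta_n:=\sup\{\|A^n\|:A\in\cR(Y),\ \|A\|\le1\}$. We have $\ell_j/(2N_j+1)\ge9^{j-1}/3$. So the last estimate and \eqref{equiv} show that $\beta_n^{1/n}\to0$ along $n=2N_j+1$. The sequence $\beta_n$ is submultiplicative, and therefore $\lim_n\beta_n^{1/n}=\inf_n\beta_n^{1/n}=0$.
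\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} R.~Arens and A.P.~Calder\'on, Analytic functions of several Banach algebra elements, {\it Ann. of Math.} {\bf 62} (1955), 204--216.

\bibitem{BP} S.~Bochner and R.S.~Phillips, Absolutely convergent Fourier expansions for non-commutative normed rings, {\it Ann. of Math.} {\bf 43} (1942), 409--418.

\bibitem{DKS} K.R.~Davidson, D.W.~Kribs, and M.E.~Shpigel, Isometric dilations of non-commuting finite rank $n$-tuples, {\it Canad. J. Math.} {\bf 53} (2001), 506--545.

\bibitem{DM} P.G.~Dixon and V.~M\"uller, A note on topologically nilpotent Banach algebras, {\it Studia Math.} {\bf 102} (1992), 269--275.

\bibitem{Go} E.S.~Golod, On nil-algebras and finitely approximable $p$-groups, {\it Izv. Akad. Nauk SSSR Ser. Mat.} {\bf 28} (1964), 273--276.

\bibitem{Gu} P.S.~Guinand, On quasinilpotent semigroups of operators, {\it Proc. Amer. Math. Soc.} {\bf 86} (1982), 485--486.

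\bibitem{HNRRR} D.~Hadwin, E.~Nordgren, M.~Radjabalipour, H.~Radjavi, and P.~Rosenthal, A nil algebra of bounded operators on Hilbert space with semisimple norm closure, {\it Integral Equations Operator Theory} {\bf 9} (1986), 739--743.

\bibitem{LS} T.H.~Lenagan and A.~Smoktunowicz, An infinite dimensional affine nil algebra with finite Gelfand--Kirillov dimension, {\it J. Amer. Math. Soc.} {\bf 20} (2007), 989--1001.

\bibitem{M} V.~M\"uller, On the joint spectral radius, {\it Ann. Polon. Math.} {\bf 66} (1997), 173--182.

\bibitem{Po1} G.~Popescu, Von Neumann inequality for $(B(\cH)^n)_1$, {\it Math. Scand.} {\bf 68} (1991), 292--304.

\bibitem{Po2} G.~Popescu, Free holomorphic functions on the unit ball of $B(\cH)^n$, {\it J. Funct. Anal.} {\bf 241} (2006), 268--333.

\bibitem{RR} H.~Radjavi and P.~Rosenthal, {\it Simultaneous Triangularization}, Springer, New York, 2000.

\bibitem{Re1} C.J.~Read, Quasinilpotent operators and the invariant subspace problem, {\it J. London Math. Soc.} {\bf 56} (1997), 595--606.

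\bibitem{Re2} C.J.~Read, A large weak operator closure for the algebra generated by two isometries, {\it J. Operator Theory} {\bf 54} (2005), 305--316.

\bibitem{RS} G.-C.~Rota and G.~Strang, A note on the joint spectral radius, {\it Indag. Math.} {\bf 22} (1960), 379--381.

\bibitem{SSS} M.~Scherer, O.~Shalit, and E.~Shamovich, On the spectral radius of operator tuples, preprint, arXiv:2605.09354.

\bibitem{ST1} V.S.~Shulman and Yu.V.~Turovskii, Joint spectral radius, operator semigroups, and a problem of W.~Wojty\'nski, {\it J. Funct. Anal.} {\bf 177} (2000), 383--441.

\bibitem{ST2} V.S.~Shulman and Yu.V.~Turovskii, Topological radicals, I. Basic properties, tensor products and joint quasinilpotence, {\it Banach Center Publ.} {\bf 67} (2005), 293--333.

\bibitem{T1} J.L.~Taylor, The analytic-functional calculus for several commuting operators, {\it Acta Math.} {\bf 125} (1970), 1--38.

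\bibitem{T2} J.L.~Taylor, A general framework for a multi-operator functional calculus, {\it Adv. Math.} {\bf 9} (1972), 183--252.

\bibitem{TS} Yu.V.~Turovskii and V.S.~Shulman, Radicals in Banach algebras and some problems in the theory of radical Banach algebras, {\it Funct. Anal. Appl.} {\bf 35} (2001), 312--314.

\end{thebibliography}

\end{document}
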